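\documentclass[a4paper,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\bn}{\mathbf{n}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{Diffusion of a positive proportion of the stochastic layer in a priori unstable Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
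\maketitle

\begin{abstract}
We consider a pendulum and any number of rotors, coupled by a perturbation $\eps f$ which is quasi-periodic in time. We give explicit open conditions on the Melnikov potential with the following consequence: for almost every $\mathcal C^r$ function $f$ satisfying them, and for all small $\eps$, the diffusing orbits fill a proportion of the stochastic layer which is bounded from below independently of $\eps$. Their actions become $\delta$-dense in a prescribed ball in a time polynomial in $1/\eps$. The regularity $r$ can be arbitrarily large.

The diffusing orbits are not obtained by shadowing. We apply the inner and the outer dynamics to a hitting probability, on a lamination of almost full dimension.
\end{abstract}

\section{Introduction}

This paper deals with the \emph{measure} of the set of diffusing orbits in \emph{a priori} unstable Hamiltonian systems. We show, for an explicit class of such systems, that these orbits occupy a fixed proportion of the stochastic layer, however small the perturbation is.

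Since the example of Arnold \cite{A}, the existence of orbits whose actions change by an amount independent of the size $\eps$ of the perturbation has been established in great generality. The methods are geometric \cite{DLS06,DH09,GLS,CL}, variational \cite{CY}, or based on the separatrix map \cite{T04,T12}. Our starting point is the work of Delshams and Huguet \cite{DH11}. They obtain diffusion for a pendulum and a rotor from explicit conditions on the Melnikov potential, by combining the inner dynamics of a normally hyperbolic invariant manifold (NHIM) with the scattering map.

These results do not say whether the phenomenon can be observed. Chirikov \cite{Ch} predicted that diffusion is the common behavior in the \emph{stochastic layer}, the region where the energy of the pendulum is of order $\eps$. The \emph{positive measure conjecture} of F\'ejoz, Guardia, Kaloshin and Rold\'an \cite[Appendix D]{FGKR} makes part of this precise: the proportion of diffusing orbits near the NHIM should stay bounded away from zero as $\eps\to0$. See also \cite[Conjecture 1.1 and Remark 1.1]{KZZ}.

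The obstacle is easy to describe. A diffusing orbit needs at least $c/\eps$ excursions along the separatrix. A shadowing argument discards a fixed fraction of the initial conditions at each excursion, and so produces an exponentially small set. Capi\'nski and Gidea \cite{CG} obtain in this way, for \emph{a priori} chaotic systems, explicit lower bounds on the measure, which tend to zero with $\eps$. The statistical results of Kaloshin, Zhang and Zhang \cite{KZZ} and of Paradela \cite{P} concern measures carried by laminations of zero volume. The wandering domains of \cite{LMS} are exponentially small and occur in specially constructed systems. We know of no published lower bound which is even polynomial in $\eps$ for typical members of an open class of \emph{a priori} unstable systems.

Our main result is Theorem \ref{main}. It gives a positive proportion, for almost every perturbation in an open set of quasi-periodic perturbations. The orbits are allowed to leave the hyperbolic region, and we make no attempt to follow them. The preservation of volume takes the place of this control.

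Several ingredients come from earlier work. We use the separatrix map (see \cite{PT}), the scattering map \cite{DLS08}, and laminations with symplectic leaves as in \cite{KZZ,P}. Gorodetski \cite{G} showed that a rapidly oscillating splitting creates horseshoes of almost full dimension. Estimating hitting probabilities of non-reversible Markov chains through their Dirichlet form is classical; see \cite{GL}. Random multiscale series over a rotation were used in the theory of Schr\"odinger operators by Chan \cite{Chan} and Chulaevsky \cite{Chu}. The effect of a very small independent noise on a strongly expanding conservative map was studied in \cite{BXY}. In our case there is no noise: each perturbation is a fixed smooth function.

In Section \ref{sec:setup} we introduce the systems and state the result, together with its limitations. Section \ref{sec:proof} contains the proof, which is divided into five parts.

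\section{Set up and main result}\label{sec:setup}

Let $\tor=\rr/2\pi\mathbb Z$ and $X=(p,q,I,\vp)\in\rr\times\tor\times\rr^d\times\tor^d$. We consider
\begin{equation}\label{ham}
H_\eps=P(p,q)+\frac{|I|^2}{2}+\eps f(X,\theta),\qquad P(p,q)=\frac{p^2}{2}+\cos q-1,
\end{equation}
where $\theta=\theta_0+\omega t\in\tor^2$. We write $\omega=(\lambda,\lambda\nu)$ and assume that, for some $c_\nu>0$ and $\alpha\ge1$,
\begin{equation}\label{dioph}
\|n\nu\|\ge c_\nu n^{-\alpha}\qquad(n\ge1).
\end{equation}
Here $\|\cdot\|$ is the distance to $\mathbb Z$.

Fix $R>1$ and let $\DD=\{P\le R,\ |I|\le R\}$. Let $\mathcal F^r$ be the Banach space of $\mathcal C^r$ functions $f(X,\theta)$ that vanish for $X\notin\DD$. Thus $\DD$ is invariant and has finite volume. Nothing is assumed about $f$ on the NHIM $\{p=q=0\}$, so large gaps are in general present. Fix also a closed ball $J\subset\{|I|<R\}$.

The upper separatrix is $p_0(t)=2/\cosh t$, $q_0(t)=4\arctan e^t$. Its \emph{Melnikov potential} is
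\[
\LL(I,\vp,\theta)=-\int_{-\infty}^{\infty}\big[f(p_0(t),q_0(t),I,\vp+It,\theta+\omega t)-f(0,0,I,\vp+It,\theta+\omega t)\big]\,dt .
\]
For $z=(I,\vp)$, $\psi\in\tor$ and a normalizing constant $A>0$, put
\begin{equation}\label{M}
M(s,z,\psi)=-\frac{\lambda}{A}\,\frac{\partial}{\partial s}\,\LL(I,\vp+Is/\lambda,\ s,\ \psi+\nu s).
\end{equation}
Our first hypothesis says that the splitting is governed by the angle $\theta_1$.

\medskip\noindent\textbf{H1.} For some $A>0$, and for all $I\in J$, all $\vp,\psi$ and $|s|\le1$,
\[
|M(0,z,\psi)|<\tfrac18,\qquad \tfrac12<\partial_sM(s,z,\psi)<2 .
\]

Then $M$ has a unique zero $s^*(z,\psi)$ in $[-1,1]$. The \emph{reduced Poincar\'e function} is
\[
\LL^*(z,\psi)=\LL(I,\vp+Is^*/\lambda,\ s^*,\ \psi+\nu s^*).
\]
We denote by $\langle\cdot\rangle$ the average with respect to $(\vp,\psi)$.

\medskip\noindent\textbf{H2.} The matrix $\Gamma(I)=\langle\partial_\vp\LL^*\otimes\partial_\vp\LL^*\rangle$ is invertible for all $I\in J$.

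\medskip
For one rotor, H2 only asks that $\LL^*(I,\cdot,\cdot)$ depend on $\vp$. Let $\UU\subset\mathcal F^r$ be the set defined by H1 and H2. It is open in the $\mathcal C^2$ topology.

It contains the perturbations of the type considered in \cite{DH11}. Indeed, suppose that near $\{P=0,\ I\in J\}$ we have
\[
f=\cos q\,\Big(\cos\theta_1+\beta\sum_{i=1}^d\cos\vp_i\Big).
\]
Then $\LL=a(\lambda)\cos\theta_1+\beta\sum_i a(I_i)\cos\vp_i$, with $a(k)=2\pi k/\sinh(\pi k/2)>0$. With $A=\lambda a(\lambda)$ we get $M=\sin s+O(\beta)$ and $\Gamma=\frac12\beta^2\operatorname{diag}(a(I_i)^2)+O(\beta^3)$. Hence $f\in\UU$ for small $\beta\ne0$.

We use \emph{almost every} in the sense of prevalence \cite{HSY}: the exceptional set is a Borel set all of whose translates are null for some compactly supported probability measure on $\mathcal F^r$.

\begin{theorem}\label{main}
Let $d\ge1$, $r\ge d+10$ and $\alpha\ge1$. There is $\lambda_0=\lambda_0(d,r,\alpha)$ such that the following holds when $\lambda\ge\lambda_0$ and $\nu$ satisfies \eqref{dioph}.

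For almost every $f\in\UU$ there are constants $c,C>0$ with this property. For every $\delta>0$ and all $0<\eps<\eps_0(f,\delta)$, the initial conditions $(X,\theta_0)$ in the layer
\[
\mathcal S_\eps=\{|P|<C\eps,\ |I|<R\}
\]
for which $\{I(t):0\le t\le\eps^{-20}\}$ is $\delta$-dense in $J$ form a set of Lebesgue measure greater than $c\operatorname{Leb}(\mathcal S_\eps)$.
\end{theorem}

The layer has measure of order $\eps\log(1/\eps)$. The proportion $c$ depends neither on $\eps$ nor on $\delta$. The proof also gives a positive proportion of the neighborhood $\{p^2+q^2<A\eps,\ I\in J\}$ of the NHIM.

\begin{rem}
The condition $\lambda\ge\lambda_0$ can be read as a condition on $f$. Any Diophantine $\omega\in\rr^2$ takes the required form, with the same $\alpha$, after a change of angles in $GL(2,\mathbb Z)$. So the conclusion holds on a non-empty open set of perturbations, up to a null set, for \emph{every} Diophantine $\omega$.
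\end{rem}

\begin{rem}
Theorem \ref{main} is not the conjecture of \cite{FGKR} in its original form. That conjecture concerns generic time-periodic perturbations, and the expected time is $\eps^{-2}\log(1/\eps)$. Here the set $\UU$ is not dense, the exponent $20$ is far from optimal, and a second frequency is needed in Part 3. The case $r=\infty$ is not covered.
\end{rem}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

In Parts 1 and 2 we compute the separatrix map and construct a lamination with symplectic leaves. At each excursion there are at least $\lambda/10$ branches, and the expansion is at most $100\lambda$. The codimension of the lamination is therefore $O(1/\log\lambda)$.

In Part 3 we regard one very fine scale of $f$ as random. The discounted probability $u$ of reaching a given ball of actions is then almost invariant in $L^2$, and almost constant on tiny balls. Since the lamination has almost full dimension, this information can be restricted to it. In Part 4 the inner and outer dynamics force $u$ to be close to $1$ on the whole lamination. Hence nearly all the orbits which come very close to the lamination diffuse. In Part 5 we show that a positive proportion of the layer does come that close.

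\paragraph{Conventions.} We put $C_0=100$. The letters $c,C$ denote positive constants independent of $\eps$ and of the scales introduced below. They may depend on $\lambda,\nu,J,R,f$, and in Parts 2--4 also on $\delta$. Measures on tori are normalized.

Let $K=\lceil\eps^{-\gamma}\rceil$. We write $\Ot(\eps^k)$ for a quantity bounded by $C\eps^kK^{C'}$, where $C'$ depends only on $d$. We fix $\gamma=\gamma(d)\in(0,1/100)$ so small that all the factors $K^{C'}$ that occur are $O(\eps^{-1/100})$. Set
\[
\gamma_1=\frac{\gamma}{8(\alpha+d+1)},\qquad \gamma_2=\frac{\gamma_1}{100},\qquad b=\lceil2\alpha\rceil+12,
\]
\[
a=21b(r+3),\qquad D=600+\lceil20a/\gamma_2\rceil .
\]
None of these numbers depends on $\lambda$, which is taken large in terms of them. Finally, $\eps$ is taken small.

\paragraph{The probability measure.} Let $\KK=\{|P|\le1,\ I\in J\}$. We choose smooth functions of $X$ with compact support in the interior of $\DD$:
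\begin{itemize}
\item $h=(h_1,\dots,h_{m_0})$, whose differentials span the cotangent space at every point near $\KK$;
\item $h_0$, supported in $|p-2|,|q-\pi|\le1/5$, and equal to $q-\pi$ when $|p-2|,|q-\pi|\le1/10$ and $I\in J$.
\end{itemize}
Let $0\le\rho\le1$ be smooth, supported in $(-1,1)$ and equal to $1$ on $[-2/3,2/3]$. For $j\ge2$ and $\ell=2\pi2^{-j}$ define
\begin{align*}
g_j&=\ell^{r+2}\rho\Big(\frac{\theta_1}{\ell}-1\Big)\sum_{k=1}^{2^j}\rho\Big(\frac{\theta_2-\nu\theta_1-k\ell}{\ell}\Big)\,\xi_{jk}\cdot h(X),\\
g_j'&=\ell^{r+2}\rho\Big(\frac{\theta_1}{\ell}-1\Big)\sum_{k=1}^{2^j}\rho\Big(\frac{\vp_1-I_1\theta_1/\lambda-k\ell}{\ell}\Big)\,\xi'_{jk}\,h_0(X).
\end{align*}
Here $\theta_1\in[0,2\pi)$, and the numerators inside the sums are reduced to $(-\pi,\pi]$. The variables $\xi_{jk}\in[-1,1]^{m_0}$ and $\xi_{jk}'\in[-1,1]$ are independent and uniformly distributed. The series $g=\sum_j(g_j+g_j')$ converges in $\mathcal F^r$, and its law has compact support.

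The conclusion of the theorem defines a Borel set of functions, because the measure in question is lower semicontinuous in $(f,\eps)$. So we fix an arbitrary $f_0\in\mathcal F^r$ and prove the conclusion for $f=f_0+g$, almost surely on the event $f\in\UU$. By separability we may restrict $f$ to a small ball, on a neighborhood of which $A$ is fixed and all constants are uniform. Changing one level $g_j$ or $g_j'$, with $j$ large, keeps $f$ in this neighborhood.

We will use McDiarmid's inequality \cite{McD}. If $V$ is a function of $n$ independent variables, and changing one of them changes $V$ by at most $\eta$, then
\begin{equation}\label{mcd}
\operatorname{Prob}(|V-\mathbb EV|>t)\le2\exp\big(-2t^2/(n\eta^2)\big).
\end{equation}

\subsection{Part 1. The separatrix map}

We take $\theta_0=(0,\psi)$ and call the time $2\pi n/\lambda$ \emph{step} $n$. The map from one step to the next is
\[
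F(X,\psi)=(F_\psi(X),\psi+2\pi\nu).
\]
We also write $T(I,\vp)=(I,\vp+2\pi I/\lambda)$.

Near the saddle there are symplectic coordinates $(x,y)$ in which $P=xy+O(x^2y^2)$ is a function of $xy$ \cite{Mo}. We straighten the perturbed NHIM, its stable and unstable manifolds and their fibers, treating $\eps$ as a variable. This is Fenichel's normal form \cite{Fe,Jo}. It gives coordinates $(x,y,z)$, which are $O(\eps)$-close to $(x,y,I,\vp)$, in which
\begin{equation}\label{fen}
\dot x=(\Upsilon(xy)+\eps a_1)x,\qquad \dot y=-(\Upsilon(xy)+\eps a_2)y,\qquad \dot z=Z_\eps(z,\theta)+\eps xy\,a_3 .
\end{equation}
Here $\Upsilon(0)=1$, and $Z_\eps=(0,I)+O(\eps)$ generates the \emph{inner flow}. The change of variables and the $a_i$ are bounded in $\mathcal C^3$, jointly with $\eps$. The construction only uses $f$ near $p=q=0$, so it does not involve the variables $\xi'_{jk}$.

Fix a small $\delta_0>0$. A \emph{pass} is a piece of orbit which goes from $\{|x|=\delta_0\}$ to $\{|y|=\delta_0\}$ along the upper ($+$) or the lower ($-$) separatrix. We attach the following quantities to it.
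\begin{itemize}
\item Its \emph{nominal time} $t$ is the starting time plus the time that the unperturbed separatrix takes from $\{|x|=\delta_0\}$ to $q=\pi$. We write $\lambda t=2\pi n+s$ with $s\in[-\pi,\pi)$, and say that the pass occurs at step $n$.
\item $v$ and $w$ are the values of $xy/(A\eps)$ at its beginning and at its end.
\item $z$ and $z^+$ are the central coordinates at its beginning and at its end, both transported to step $n$ by the inner flow.
\end{itemize}
The \emph{data} of the pass are $Y=(\pm,v,s,z,\psi)$, where $\psi$ is the value of $\theta_2$ at step $n$. The separatrix map $\RR$ sends $Y$ to the data $Y'$ of the next pass. That pass occurs $m$ steps later, and we call $m$ the \emph{gap}.

The map $\RR$ preserves the flux of Lebesgue measure through $\{|x|=\delta_0\}$. Dividing the flux by a constant multiple of $\eps$, we get an invariant measure
\[
d\mu=(1+\Ot(\eps))\,dv\,ds\,dz\,d\psi\qquad(|v|\le K).
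\]
For bounded $v$, the position $X$ at step $n$ is a one-to-one function of the data. This function has derivative $O(1)$, inverse derivative $O(1/\eps)$ and Jacobian of order $\eps$.

Let $M_+=M$, and define $M_-$ in the same way with the lower separatrix.

\begin{lemma}\label{sep}
There is $c_\eps=\log(1/\eps)+\mathrm{const}$ such that, for $|v|\le K$ and $|w|\ge\eps^5$,
\begin{align}
w&=v+M_\pm(s,z,\psi)+\Ot(\eps),& z^+&=z+\Ot(\eps),\label{pass}\\
s'&=s-2\pi m+\lambda(c_\eps-\log|w|)+\Ot(\eps),& v'&=w\,e^{\Ot(\eps)},\label{loc}\\
z'&=T^mz+\Ot(\eps),&\psi'&=\psi+2\pi\nu m.\label{cen}
\end{align}
The separatrix changes exactly when $w<0$. The remainders are estimated in $\mathcal C^1$. In \eqref{pass} they are functions of $(v,s,z)$, and in \eqref{loc}, \eqref{cen} they are functions of the independent variables $(v,s,z,\log|w|)$.

Moreover, $z'$ is $\Ot(\eps^2)$-close to the image of $z^+$ under $m$ steps of the inner flow. For an upper pass with $|s|\le1$, $I\in J$ and $v,w=O(\eps)$,
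\begin{equation}\label{scat}
z^+=z+\eps\,(\partial_\vp\LL^*,-\partial_I\LL^*)(z,\psi)+\Ot(\eps^2).
\end{equation}
\end{lemma}

\begin{proof}
A pass lasts a bounded time, so its outcome is a smooth function of $(xy,t,z,\eps)$. For $\eps=0$ it preserves $xy$, it has $z^+=z$, and its duration is a smooth function of $xy$. Substitute $xy=A\eps v$ and expand in $\eps$. By Melnikov's formula, the first order change of $xy$ is $A\eps M_\pm$. This gives \eqref{pass}, and shows that the duration is constant up to $\Ot(\eps)$.

When $v=w=0$ the orbit is homoclinic and $z\mapsto z^+$ is the scattering map. In this case \eqref{scat} is its first order expansion \cite{DLS08,DH11}. If $v,w=O(\eps)$, then by H1 the pair $(v,s)$ is $O(\eps)$-close to its homoclinic value. The $\mathcal C^1$ estimate of $z^+-z$ then gives \eqref{scat}.

Between two passes we use the variables $\log|x|$, $\log|xy|$ and $z$. By \eqref{fen}, their time derivatives are $1+\Ot(\eps)$, $\Ot(\eps)$ and $Z_\eps+\Ot(\eps^2)$. These estimates hold in $\mathcal C^1$ with respect to the same variables and $\theta$. The linearized equations are nilpotent up to $\Ot(\eps)$, and the time is $O(\log(1/\eps))$. Hence the derivative of the flow is $\Ot(1)$. Integrating from $|x|=A\eps|w|/\delta_0$ to $|x|=\delta_0$ gives the remaining assertions.
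\end{proof}

\subsection{Part 2. A lamination of almost full dimension}

Put $W(m)=\exp(c_\eps-2\pi m/\lambda)$. For $w>0$, the first equation in \eqref{loc} reads
\begin{equation}\label{cross}
\log w=\log W(m)+(s-s')/\lambda+\Ot(\eps).
\end{equation}
A gap $m$ is \emph{admissible} if $\eps^4\le W(m)\le1/4$. An \emph{admissible segment} is an orbit segment made of at most $10K+1$ consecutive upper passes, with admissible gaps and with $|s_j|\le1$, $0\le v_j\le1/3$, $I_j\in J$. Its passes occur at steps $n_j$, and $m_j=n_{j+1}-n_j$.

When comparing two segments, we denote differences by $\Delta$ and put $e_j=|\Delta v_j|+|\Delta s_j|$.

\begin{lemma}\label{comp}
Consider two admissible segments with the same $\psi$ and the same steps $n_j$, $i_-\le j\le i_+$. Assume that $\Delta z_i=0$ for some $i$.
\begin{itemize}
\item[(a)] If $i_-\le i-k$ and $i+k\le i_+$, then $e_i\le C(C_0/\lambda)^k$.
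\item[(b)] If $\Delta v_{i_-}=O(\eps)$, and either $\Delta s_{i_+}=0$ or $\Delta w_{i_+}=O(\eps)$, then $\Delta z_j$ and $\Delta z_j^+$ are $\Ot(\eps^2)$ for all $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E_k$ be the maximum of $e_j$ over $|j-i|\le k$. By \eqref{cen} and \eqref{cross},
\[
|\Delta z_{j+1}-T^{m_j}\Delta z_j|\le\Ot(\eps)(e_j+e_{j+1}+|\Delta z_j|).
\]
The powers of $T$ grow linearly. Summing from $i$, we get
\begin{equation}\label{dz}
|\Delta z_j|\le\Ot(\eps)E_k\qquad(|j-i|\le k).
\end{equation}
Next, \eqref{cross}, \eqref{loc}, \eqref{pass} and H1 give
\begin{align*}
|\Delta w_j|+|\Delta v_{j+1}|&\le(e_j+e_{j+1})/\lambda+|\Delta z_j|,\\
|\Delta s_j|&\le3|\Delta w_j|+3|\Delta v_j|+C|\Delta z_j|.
\end{align*}
Hence, at every interior index,
\[
e_j\le\frac{14}{\lambda}\max(e_{j-1},e_j,e_{j+1})+C(|\Delta z_{j-1}|+|\Delta z_j|).
\]
Together with \eqref{dz} this gives $E_{k-1}\le(C_0/\lambda)E_k$, and (a) follows by iteration.

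In case (b), the same bound on $e_j$ holds at the two ends with an additional term $O(\eps)$. So $\max e_j=O(\eps)$, and we conclude by \eqref{dz} and \eqref{pass}.
\end{proof}

An \emph{itinerary} is a sequence of steps $\bn=(n_j)_{|j|\le5K}$ with admissible gaps. The index $0$ may be omitted. The \emph{leaf} $\Lambda(\bn,\psi)$ is the set of admissible segments with these steps, with $\theta_0=(0,\psi)$, and with $v_{-5K}=0$ and $s_{5K}=0$. We only consider the part of a leaf over a fixed compact subset of the interior of $J$. We take this subset large enough to contain, in its interior, the supports of all the test functions used below.

\begin{lemma}\label{leaf}
For each $i$, the variable $z_i$ is a global $\mathcal C^1$ coordinate on the leaf. The functions $v_j$, $s_j$ and, for $j<5K$, $\log w_j$ have derivatives $\Ot(1)$. The value of $(I,\vp)$ at step $n$ is $T^{n-n_i}z_i+\Ot(\eps)$ in $\mathcal C^1$.

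The $d$-th power of the symplectic form, suitably normalized, induces a measure on the leaf. This measure does not depend on the time at which it is computed, and
\[
d\vol=(1+\Ot(\eps))\,dz_i .
\]
\end{lemma}

\begin{proof}
Fix $z_i$ and a sequence $(s_j)$ in $[-1,1]$. The equations \eqref{cross}, \eqref{cen} and $v_{j+1}=w_je^{\Ot(\eps)}$ are an $\Ot(\eps)$ perturbation of explicit formulas. They determine all the $\log w_j,v_j,z_j$ by contraction. It remains to solve \eqref{pass}, which becomes
\[
M(s_j,T^{n_j-n_i}z_i,\psi_j)=W(m_j)e^{(s_j-s_{j+1})/\lambda}-W(m_{j-1})e^{(s_{j-1}-s_j)/\lambda}+\Ot(\eps)
\]
for $j<5K$. The second term is absent for $j=-5K$.

The right-hand side has modulus less than $1/3$, whereas H1 gives $\pm M(\pm1,\cdot,\cdot)>3/8$. We can therefore solve for the $s_j$ on the left. This defines a map of the cube of sequences into itself, with Lipschitz constant at most $4/\lambda$. Its fixed point gives the leaf, and differentiation gives the stated bounds.

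The flow preserves the symplectic form. At step $n_i$ we have $dP\neq0$ in the plane $(p,q)$, while $P=\Ot(\eps)$ in $\mathcal C^1$ along the leaf. Hence $dp\wedge dq=\Ot(\eps)$ on the leaf, which gives the formula for $d\vol$.
\end{proof}

Let $\MM=\{m:1/10\le W(m)\le1/4\}$. It is an interval of integers, and $\lambda/10\le\#\MM\le\lambda$. Choose $m_*$ with $\eps\le W(m_*)\le2\eps$. Then $W(2m_*)$ is of order $\eps^3$. We use three random itineraries:
\begin{itemize}
\item $\bn^0$ has $n_0=0$ and independent gaps, uniformly distributed in $\MM$;
\item $\bn^1$ is the same, except that $m_{-1}=m_0=m_*$;
\item $\bn^2$ is obtained from $\bn^1$ by deleting the pass at step $0$.
\end{itemize}
We denote by $\Av$ the average over the gaps and over $\psi$. The perturbation $f$ is fixed here.

Given $\sigma\in[\eps^a,\eps^{20}]$ and a function $\phi(X,\psi)$, let $\widetilde\phi(X,\psi)$ be the mean of $\phi(\cdot,\psi)$ on the ball of radius $\sigma$ centered at $X$. On a leaf, $\widetilde\phi[n]$ denotes the value of $\widetilde\phi$ at the position and phase of the orbit at step $n$.

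The next lemma expresses that the lamination has almost full dimension. Its point is that the exponent $17$ does not depend on $a$.

\begin{lemma}\label{dens}
For each of the three itineraries, for $|i|\le4K$, $l\ge0$ and $\phi\ge0$,
\[
\Av\Big(\mathbf 1_{\{l<m_i\}}\int_\Lambda\widetilde\phi[n_i+l]\,d\vol\Big)\le\eps^{-17}\int_{\KK\times\tor}\phi .
\]
\end{lemma}

\begin{proof}
The phase $\psi_i$ is uniform and independent of the gaps. Fix it, shift time so that $n_i=0$, and fix a ball of radius $\sigma$. Suppose that two leaves contain orbits which are in this ball at step $l$. We show that many of their gaps coincide.

The vector field has Lipschitz constant $1+O(\eps)$, and a gap lasts at most $4\log(1/\eps)+C$. So the two positions at step $0$ are $C\sigma\eps^{-4}$-close, and the data of pass $i$ are $C\sigma\eps^{-5}$-close.

We propagate this bound forwards. By \eqref{pass}, $|\Delta w_j|\le3e_j+C|\Delta z_j|$. As long as $\lambda|\Delta\log w_j|\le1$, equation \eqref{loc} gives $2\pi|\Delta m_j|\le5+\Ot(\eps)$, so the gaps agree. For a gap in $\MM$ we have $w_j\ge1/20$, and then
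\[
e_{j+1}\le 70\lambda\,(e_j+C|\Delta z_j|).
\]
The gaps $m_*$ and $2m_*$ cost altogether an extra factor $C\eps^{-3}$. As in \eqref{dz}, $|\Delta z_j|$ is at most $\Ot(1)|\Delta z_i|$ plus $\Ot(\eps)$ times the largest of $e_i,\dots,e_j$. Backwards, we obtain in turn $\Delta\log w_j$ from $\Delta v_{j+1}$, then $\Delta m_j=0$ and $\Delta s_j$ from \eqref{loc}, and then $\Delta v_j$ from \eqref{pass}. The bounds are the same.

After $k$ passes the differences are thus at most $(C_0\lambda)^k\,\Ot(1)\,\sigma\eps^{-8}$. The two itineraries therefore share $k$ gaps on each side of pass $i$, where
\[
(C_0\lambda)^{-k}=\Ot(1)\,\sigma\eps^{-8}.
\]
Define $\kappa$ by $\lambda/10=(C_0\lambda)^{1-\kappa}$. The probability that the leaf meets the ball at step $l$ is at most
\[
(10/\lambda)^{2k-2}\le\Ot(1)\,\eps^{-16}\sigma^{2-2\kappa}.
\]
By Lemma \ref{leaf}, the part of a leaf which is in the ball at step $l$ has volume at most $C\sigma^{2d}$. The ball has measure $c\sigma^{2d+2}$. By Fubini's theorem, the lemma holds with the factor $\Ot(\eps^{-16})\sigma^{-2\kappa}$. This is at most $\eps^{-17}$ once $\lambda$ is so large that $4\kappa a\le1$.
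\end{proof}

\subsection{Part 3. A function which detects diffusion}

A \emph{target} is a closed ball $\TT$ in the interior of $J$, with rational center and radius. We denote by $2\TT$ the concentric ball of double radius. Let
\[
\Pi=\{|P|\le\eps\log(1/\eps),\ |q-\pi|\le1,\ |I|\le R\}\times\tor .
\]

\begin{prop}\label{hit}
Almost surely the following holds. For every target $\TT$ and all small $\eps$ there are $\sigma\in[\eps^a,\eps^{20}]$, independent of $\TT$, and a function $u:\DD\times\tor\to[0,1]$ with these properties.
\begin{itemize}
\item[(i)] $u=1$ when $I\in\TT$.
\item[(ii)] Let $\phi(X,\psi)$ be the mean of $|u(X',\psi+2\pi\nu)-u(X,\psi)|^2$ over $|X'-F_\psi(X)|<3\sigma$. Then
\[
\int_{\KK\times\tor}\phi+\int_{\KK\times\tor}|u-\widetilde u|^2\le C\eps^{20}.
\]
\item[(iii)] The points of $\Pi$ at which $u\ge1-\eps^{\gamma_1/4}$, and whose action does not enter $2\TT$ within $\eps^{-20}$ steps, form a set of measure at most $\eps^{1+\gamma_1/5}$.
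\end{itemize}
\end{prop}

\begin{proof}
Let $N$ be a power of $2$, and consider the interval of those $\eps$ for which $N\le\eps^{-20}<2N$. We use the level $j$ with $\ell=2\pi N^{-b}$, and freeze all the variables except the $\xi_{jk}$ of this level. At first we take $\eps$ in a net of mesh $e^{-N^2}$ of the interval. Put $\sigma=\eps\ell^{r+3}$.

\emph{A Markov chain.} The map $F_\psi$ involves only those $\xi_{jk}$ for which $k\ell$ is within $\ell$ of $\psi$. By \eqref{dioph}, any $N$ consecutive phases are more than $2\ell$ apart. Hence the first $N$ steps of any orbit have the law of a Markov chain, in which $g_j$ is replaced by an independent copy at each step. This chain preserves Lebesgue measure on $\DD\times\tor$.

Let $\mathcal P$ be its transition operator, let $\tau\ge0$ be the first step at which $I\in\TT$, and define
\[
u=\mathbb E\,(1-1/N)^\tau .
\]
Property (i) is clear. For $I\notin\TT$ we have $\mathcal Pu-u=\mathcal Pu/N$. By the invariance of the measure,
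\begin{equation}\label{dir}
\frac12\int\mathbb E\,|u\circ F-u|^2=\int(1-u)(\mathcal Pu-u)\le\frac CN .
\end{equation}

\emph{Proof of (ii).} Let $F^0$ be the map obtained by setting $g_j=0$. The term $g_j$ acts during a time $2\ell/\lambda$. By the variational equation,
\[
\frac{\partial F_\psi(X)}{\partial\xi_{jk}}=\frac{\sigma}{\lambda}\Big(\int\rho\Big)\,\rho\Big(\frac{\psi-k\ell}{\ell}\Big)\big(DF^0_\psi(X)\,\mathcal X_h(X)+O(\ell)\big),
\]
where the columns of $\mathcal X_h$ are the Hamiltonian vector fields of the $h_i$. For one value of $k$ the cut-off equals $1$, and $\mathcal X_h$ is onto near $\KK$. So, for $X$ near $\KK$, the law of $F_\psi(X)$ has density at least $c\sigma^{-2d-2}$ on a ball of radius $c\sigma$ about $F^0_\psi(X)$.

Let $u_\eta(X,\psi)=u(X+\eta,\psi)$, and take $L^2$ norms on neighborhoods of $\KK\times\tor$. By \eqref{dir}, the mean of $\|u_\eta\circ F^0-u\|_2^2$ over $|\eta|<c\sigma$ is at most $C/N$. Compare $\eta$ with $\eta+\eta'$, average in $\eta$, and use that $F^0$ preserves volume. We get
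\[
\|u_{\eta'}-u\|_2\le CN^{-1/2}\qquad\text{for every }|\eta'|<c\sigma/2.
\]
By the triangle inequality, both $\|u_\eta-u\|_2$ and $\|u_\eta\circ F^0-u\|_2$ are $O(N^{-1/2})$ whenever $\eta=O(\sigma)$. Since $|F_\psi-F_\psi^0|\le C\sigma$, this proves (ii) for every value of the $\xi_{jk}$.

\emph{Proof of (iii).} Let $V$ be the measure of the set of points with $u\ge1-2\eps^{\gamma_1/4}$ and $\tau>N$, inside the set defined like $\Pi$ with twice the bound on $|P|$. Since $\operatorname{Prob}(\tau>N)\le2(1-u)$, we have
\[
\mathbb EV\le C\eps^{1+\gamma_1/4}\log(1/\eps).
\]
One variable $\xi_{jk}$ affects the first $N$ steps only for $\psi$ in a set of measure $CN\ell$. There are $2\pi/\ell$ variables. By \eqref{mcd}, we have $V\le\mathbb EV+1/N$ except with probability $2e^{-cN^8}$. This is summable over the net and over $N$, so the Borel--Cantelli lemma applies.

For a general $\eps$ we take the $u$ and $\sigma$ of the nearest point of the net. The orbits of the two systems stay $e^{CN-N^2}$-close during $N$ steps. Hence (ii) persists, and so does (iii), thanks to the factors $2$ that we have allowed.
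\end{proof}

\subsection{Part 4. Combination of the inner and the outer dynamics}

Fix closed balls $J_1\subset\operatorname{int}J_0$ and $J_0\subset\operatorname{int}J$, a target $\TT$, and the function $u$ of Proposition \ref{hit}. This part is deterministic as far as $f$ is concerned.

On a leaf we write $u_i=\widetilde u[n_i]$. The map $F_\psi$ has Lipschitz constant at most $2$, so
\[
|\widetilde u\circ F-\widetilde u|^2\le C\widetilde\phi .
\]
By Lemma \ref{dens}, Proposition \ref{hit}(ii) and the Cauchy--Schwarz inequality, one step changes $\widetilde u$ by at most $C\eps^{3/2}$ on average over the leaves. Adding $\Ot(1)$ steps, we obtain for each of the three itineraries
\begin{equation}\label{transp}
\Av\int_\Lambda|u_i-u_{i'}|\,d\vol=\Ot(\eps^{3/2})\qquad(|i|,|i'|\le4K).
\end{equation}

For the itinerary $\bn^0$, regard $u_0$ as a function of $(z_0,\psi)$. Let $\bar u(I)$ be its average over the gaps and over $(\vp,\psi)$. In the next two lemmas, $G(z,\psi)$ is a fixed $\mathcal C^2$ function with compact support in $\operatorname{int}J\times\tor^{d+1}$.

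\begin{lemma}[Inner dynamics]\label{inner}
\[
\Av\int_{\Lambda(\bn^1,\psi)}u_0\,G(z_0,\psi)\,d\vol=\int\bar u\,\langle G\rangle\,dI+O(\eps^{\gamma_1}).
\]
\end{lemma}

\begin{proof}
By \eqref{transp} we may replace $u_0$ by $u_{3K}$. We integrate in the variable $\zeta=(z_{3K},\psi_{3K})$. With $\mathbf T(z,\psi)=(Tz,\psi+2\pi\nu)$ we have
\[
G(z_0,\psi)=G(\mathbf T^{-n_{3K}}\zeta)+\Ot(\eps).
\]
The function $\widetilde u$ has Lipschitz constant $C/\sigma$ in $X$. By Lemma \ref{comp}(a), up to an error $C2^{-K}/\sigma$, the function $u_{3K}(\zeta)$ depends only on the gaps $m_{2K},\dots,m_{4K-1}$. Up to the same error, its average over these gaps and over the angles is $\bar u$.

The gaps $m_1,\dots,m_K$ are independent of all the others. So it suffices to show that the average $\widehat G$ of $G\circ\mathbf T^{-(m_1+\dots+m_K)}$ satisfies $\|\widehat G-\langle G\rangle\|_2\le C\eps^{\gamma_1}$.

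Averaging multiplies the Fourier mode $(k,l)$ in $(\vp,\psi)$ by a number of modulus at most
\[
\big(1-c\,\|k\cdot I/\lambda+l\nu\|^2\big)^K,
\]
because $\MM$ contains two consecutive integers. Put $\beta=\gamma_1/\gamma$. The modes with $|(k,l)|>K^\beta$ contribute at most $CK^{-\beta}$ to the norm.

There are at most $CK^{1/8}$ other non-zero modes. Each is multiplied by at most $e^{-cK^{1/3}}$, unless $\|k\cdot I/\lambda+l\nu\|<K^{-1/3}$. For $k=0$ this is excluded by \eqref{dioph}. For $k\ne0$ it happens on a set of actions of measure at most $CK^{-1/3}$. Thus
\[
\|\widehat G-\langle G\rangle\|_2^2\le CK^{-2\beta}+CK^{1/8-1/3}\le C\eps^{2\gamma_1}.\qedhere
\]
\end{proof}

Write $\{G,\LL^*\}=\partial_IG\cdot\partial_\vp\LL^*-\partial_\vp G\cdot\partial_I\LL^*$.

\begin{lemma}[Outer dynamics]\label{outer}
\[
\Av\int_{\Lambda(\bn^1,\psi)}u_0\,\{G,\LL^*\}(z_0,\psi)\,d\vol=\Ot(\eps^{1/2}).
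\]
\end{lemma}

\begin{proof}
Let $\Lambda^1,\Lambda^2$ be the leaves of $\bn^1,\bn^2$. We omit the argument $\psi$. On $\Lambda^2$, let $\hat z$ be the point $z^+_{-1}$ transported to step $0$ by the inner flow.

Pair the orbits of the two leaves which have the same $z_{2K}$. They share the steps $n_1,\dots,n_{5K}$, and both have $v_1=O(\eps)$ and $s_{5K}=0$. Lemma \ref{comp}(b) gives $\Delta z_1=\Ot(\eps^2)$. By Lemma \ref{sep}, it follows that $z_0^+$ on $\Lambda^1$ equals $\hat z+\Ot(\eps^2)$.

In the space of data $(v,s,z)$ of pass $2K$, the two leaves are graphs over $z$ with slopes $\Ot(1)$. By Lemma \ref{comp}(a) they are $C2^{-K}$-close. Extend $G(\hat z)$ from $\Lambda^2$ to this space as a function of $z$ alone. Then $\widetilde u\,G(\hat z)$ has Lipschitz constant $\Ot(1)/\sigma$ and compact support in $z$. Both volumes come from the same closed form. By Stokes' theorem on the linear homotopy between the graphs, the integrals of $\widetilde u\,G(\hat z)$ over the two leaves differ by at most $\Ot(1)2^{-K}/\sigma$. Therefore
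\begin{equation}\label{fut}
\int_{\Lambda^1}u_{2K}\,G(z_0^+)\,d\vol=\int_{\Lambda^2}u_{2K}\,G(\hat z)\,d\vol+\Ot(\eps^2).
\end{equation}

Now pair the orbits which have the same $z_{-2K}$. They share the steps $n_{-5K},\dots,n_{-1}$, and both have $v_{-5K}=0$ and $w_{-1}=O(\eps)$. So $\Delta z_{-1}^+=\Ot(\eps^2)$, and this time $z_0$ on $\Lambda^1$ equals $\hat z+\Ot(\eps^2)$. The same argument gives
\begin{equation}\label{past}
\int_{\Lambda^1}u_{-2K}\,G(z_0)\,d\vol=\int_{\Lambda^2}u_{-2K}\,G(\hat z)\,d\vol+\Ot(\eps^2).
\end{equation}
Subtract \eqref{past} from \eqref{fut}, average, and apply \eqref{transp} on both leaves:
\[
\Av\int_{\Lambda^1}u_0\,\big(G(z_0^+)-G(z_0)\big)\,d\vol=\Ot(\eps^{3/2}).
\]
By \eqref{scat}, $G(z_0^+)-G(z_0)=\eps\{G,\LL^*\}(z_0)+\Ot(\eps^2)$. It remains to divide by $\eps$.
\end{proof}

We now combine the two lemmas. An integration by parts in $\vp$ gives
\[
\langle\{G,\LL^*\}\rangle=\operatorname{div}_I\langle G\,\partial_\vp\LL^*\rangle .
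\]
Choose smooth probability densities $\chi_0,\chi_1$ with compact support in $\operatorname{int}J$. We take $\chi_0$ positive near $J_0$, and $\chi_1$ supported in $\operatorname{int}\TT$. There is a smooth vector field $\mathcal V$, compactly supported in $\operatorname{int}J$, with $\operatorname{div}\mathcal V=\chi_0-\chi_1$. Using H2, set
\[
G=\mathcal V\cdot\Gamma^{-1}\partial_\vp\LL^* .
\]
Then $\langle\{G,\LL^*\}\rangle=\chi_0-\chi_1$. Apply Lemma \ref{outer} to $G$ and Lemma \ref{inner} to $\{G,\LL^*\}$. Since $\bar u=1$ on the support of $\chi_1$, we obtain
\begin{equation}\label{one}
\int(1-\bar u)\,\chi_0\,dI\le C\eps^{\gamma_1}.
\end{equation}

To return from the leaves to Lebesgue measure, we define
\[
\BB=\{\text{upper passes with }|s|\le1,\ \tfrac19\le v\le\tfrac15\},\qquad \mathcal G_k=\bigcap_{i=0}^k\RR^{-i}\BB .
\]
Let $k_*$ be the least integer with $(C_0/\lambda)^{k_*}\le\sigma^2$. Then
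\begin{equation}\label{kstar}
k_*\le5a\log(1/\eps)/\log\lambda .
\end{equation}

\begin{prop}\label{deep}
The data in $\mathcal G_{2k_*}\cap\{I\in J_0\}$ whose action does not enter $2\TT$ during the $\eps^{-20}$ steps that follow pass $k_*$ form a set of $\mu$-measure at most $C\eps^{\gamma_1/5}$.
\end{prop}

\begin{proof}
Write $k=k_*$ and $\mathcal H=\RR^k(\mathcal G_{2k}\cap\{I\in J_0\})$. We evaluate $u$ on data by taking the position and phase at the step of the pass. These points lie in $\Pi$, and $\mu$ is comparable to $\eps^{-1}$ times their Lebesgue measure. By Proposition \ref{hit}(ii),
\[
\int_{\mathcal H}|u-\widetilde u|\,d\mu\le C\eps^9.
\]

Each $Y\in\mathcal H$ is the middle pass of an admissible segment whose gaps form a word $\mathbf m\in\MM^{2k}$. Take any realization of $\bn^0$ with the central word $\mathbf m$. By Lemma \ref{comp}(a), $Y$ is $C(C_0/\lambda)^k$-close to the point of its leaf with the same $(z_0,\psi)$. This has two consequences.

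First, $\widetilde u(Y)=u_0(z_0,\psi)+O(\sigma)$. Second, for given $\mathbf m,z_0,\psi$, the possible pairs $(v,s)$ fill an area at most $C(C_0/\lambda)^{2k}$. Since $\#\MM\le\lambda$, this area is at most $CC_0^{2k}$ times the probability of $\mathbf m$. Summing over $\mathbf m$ and using \eqref{one},
\[
\int_{\mathcal H}(1-u)\,d\mu\le C\eps^9+CC_0^{2k}\eps^{\gamma_1}\le C\eps^{\gamma_1/2}.
\]
The last inequality follows from \eqref{kstar} for large $\lambda$. So $u\ge1-\eps^{\gamma_1/4}$ on $\mathcal H$, outside a set of $\mu$-measure $C\eps^{\gamma_1/4}$. We conclude by Proposition \ref{hit}(iii).
\end{proof}

\subsection{Part 5. From the lamination to a positive proportion}

The measure of $\mathcal G_{2k_*}$ tends to zero with $\eps$. We will show that most points of $\mathcal G_k$ later enter the much smaller set $\mathcal G_{Dk}$. Iterating, we will reach $\mathcal G_{2k_*}$ from a value of $k$ which stays bounded as $\eps\to0$.

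\paragraph{Unstable curves.} Consider a curve of data of upper passes, with $|s|\le1$ and $I\in J$. We call it \emph{unstable} if $|dv|\le|ds|/8$ and $dz=\Ot(\eps)\,ds$ along it. By H1 we then have $|ds|/4\le|dw|\le3|ds|$. On the part where $1/20\le w\le1/4$, equation \eqref{loc} gives
\begin{equation}\label{exp}
\tfrac12\lambda|ds|\le|ds'|\le C_0\lambda|ds|,\qquad|dv'|\le|ds'|/8 .
\end{equation}
The bound on $dz$ persists for $K$ iterates, by the summation used for \eqref{dz}.

An unstable curve is \emph{full} if it lies in $\BB$ and $s$ runs through $[-1,1]$ on it. Along a full curve, $w$ covers a fixed neighborhood of $[1/9,1/5]$. By \eqref{loc}, its image contains at least $\lambda/20$ full curves. Applying this to the segments on which only $s$ varies, we get
\begin{equation}\label{low}
\mu(\mathcal G_k\cap\{I\in J_1\})\ge c\,(20C_0)^{-k}\qquad(k\le K).
\end{equation}

From now on $L$ is a large power of $2$, with $L\le\eps^{-\gamma_2}$. An orbit starting in $\BB$ is \emph{tame} if $|w|\ge L^{-3}$ in its first $3L$ passes. Lemma \ref{sep} applies to all these passes. We need to know that $v$ grows more slowly than linearly.

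\begin{lemma}\label{conf}
A tame orbit has $|v|\le CL^{5/6}$ in its first $3L$ passes.
\end{lemma}

\begin{proof}
Let $\Theta=(\vp+Is/\lambda,s,\psi+\nu s)$ and $\Omega=(I,\omega)$. Up to errors $\Ot(\eps)$, the action is constant and
\begin{equation}\label{limit}
v'=v+M_\pm(I,\Theta),\qquad\Theta'=\Theta+(c_\eps-\log|v'|)\,\Omega .
\end{equation}
By \eqref{M}, the Fourier coefficients of $M_\pm$ in $\Theta$ have modulus $|k\cdot\Omega|\,|\LL_{\pm,k}|/A$. Moreover $\sum_k(1+|k|)|\LL_{\pm,k}|\le C$, since $r\ge d+10$.

Let $V\le CL$ be large, put $n=\lfloor V^{1/4}\rfloor$, and define
\[
\Phi(t)=\max_{\pm,\,\Theta}\Big|\sum_{i<n}M_\pm(I,\Theta+2it\Omega)\Big| .
\]
For real $\beta$, the integral of $|\beta|\,|\sum_{i<n}e^{2\sqrt{-1}\,i\beta t}|$ over a unit interval of $t$ is at most $C(1+|\beta|)\log n$. Hence the integral of $\Phi$ over a unit interval is at most $C\log n$. So $\Phi(c_\eps-\log|v|)\le C\log n$ for $|v|$ in a set $E\subset[V,2V]$ of measure at least $V/2$.

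Divide the orbit into blocks of $2n$ passes. Within a block $v$ moves by at most $Cn$. Suppose that the interval swept by $|v|$ during a block contains a point $v_0\in E$. Replacing $\log|v'|$ by $\log v_0$ in \eqref{limit} changes the angles by at most $Cn^2/V$. Summing separately over even and odd passes, we see that the net change of $v$ in the block is at most
\[
2\Phi(c_\eps-\log v_0)+Cn^3/V+\Ot(\eps)\le C\log n.
\]
Crossing $[V,2V]$ therefore takes at least $cV/\log n$ blocks. This is more than $V^{6/5}$ passes.
\end{proof}

Put $k(L)=\lceil24(r+4)\log L/\log\lambda\rceil$.

\begin{prop}\label{descent}
Almost surely there is $L_0$ with the following property. For every power of two $L\ge L_0$ and every $\eps$ with $L\le\eps^{-\gamma_2}$,
\[
\mu\big\{Y\in\mathcal G_{k(L)}:\ I\in J_0,\ \RR^iY\notin\mathcal G_{Dk(L)}\text{ for }0\le i\le2L\big\}\le CL^{-1/100}.
\]
\end{prop}

\begin{proof}
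Write $k=k(L)$. We use the level $j$ with $\ell=2\pi L^{-12}$, so that $\ell\ge1/K$. We freeze all the variables except the $\xi'_{jk'}$, $1\le k'\le 2^j$.

Cover $J_0$ by a grid of cubes $Q$ of side $\sqrt\eps$. A tame orbit starting with $I\in Q$ keeps $I\in2Q$ for $3L$ passes. By the invariance of $\mu$, the non-tame points with $I\in Q$ have measure at most $CL^{-2}|Q|$. Let $|Q|\,V(\eps,Q)$ be the measure of the tame points of $\mathcal G_k\cap\{I\in Q\}$ that do not enter $\mathcal G_{Dk}$ within $2L$ passes. We estimate $V$ in four steps.

\emph{Step 1: one attempt, in an independent model.} Replace $g_j'$ by an independent copy at each step of time. The data then form a Markov chain which preserves $\mu$. The previous estimates remain valid, since $M$ only changes by $O(\ell)$ in $\mathcal C^1$.

Fix $Y\in\BB$ with $I$ near $J_0$. At the step of its pass, the orbit meets a term of $g'_j$ whose second cut-off equals $1$. Let $\xi$ be the coefficient of this term, and freeze all the others. There $h_0=q-\pi$ and $p$ is close to $2$. So, with $\varsigma=\ell^{r+3}$,
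\[
c\varsigma\le|\partial w/\partial\xi|\le C\varsigma.
\]
The derivatives of $z^+$ and of the final time of the pass are $O(\eps\varsigma/\ell)$. As $\xi$ varies, $\RR Y$ therefore describes an unstable curve.

Suppose that $Y\in\mathcal G_k$ for some value $\xi^*$ with $|\xi^*|\le1-L^{-1/100}$. By H1, the corresponding orbit has $|s_i|\le1/2$ for $i<k$. At pass $1$, the curve extends a distance $c\varsigma L^{-1/100}$ in $s$ on both sides of this orbit. Iterate it, keeping at each pass only the part with $|s-s_i|\le1/100$. By \eqref{exp}, each side grows by a factor at least $\lambda/2$ until it has length $1/100$. Once both do, $w$ covers $[w_i-1/400,w_i+1/400]$, and the next image contains a full curve.

Thus there is a full curve at a pass $k_1$ determined by
\[
(\lambda/2)^{k_1}\asymp L^{1/100}/\varsigma .
\]
The definition of $k(L)$ ensures that $k_1<k$. After $Dk$ further passes there are $(\lambda/20)^{Dk}$ full curves. By \eqref{exp}, the values of $\xi$ for which $\RR^{k_1}Y\in\mathcal G_{Dk}$ have probability at least
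\[
\frac{c\,(\lambda/20)^{Dk}}{\varsigma\,(C_0\lambda)^{k_1+Dk}}\ge cL^{-1/100}(20C_0)^{-(D+1)k}\ge L^{-1/50}.
\]
The last inequality holds for $\lambda$ large in terms of $D$ and $r$.

Let $\mathcal A$ be the set of $Y\in\BB$, with $I$ near $J_0$, for which $\operatorname{Prob}(Y\in\mathcal G_k)\ge2L^{-1/100}$. For $Y\in\mathcal A$, a value $\xi^*$ as above exists with probability at least $L^{-1/100}$. Hence
\begin{equation}\label{try}
\operatorname{Prob}(\RR^{k_1}Y\in\mathcal G_{Dk})\ge L^{-3/100}\qquad(Y\in\mathcal A).
\end{equation}

\emph{Step 2: many attempts.} The points outside $\mathcal A$ contribute at most $CL^{-1/100}$ to $\mathbb EV$. Realize the chain as an invertible measure preserving skew product over the shift of the independent copies. Let $\mathcal A_0$ be the set of its tame points in $\mathcal A\cap\{I\in Q\}$ that return to $\mathcal A$ fewer than $L^{1/12}$ times in $L$ passes.

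A point belongs to at most $L^{1/12}+1$ of the first $L$ images of $\mathcal A_0$. By Lemma \ref{conf}, these images lie in a set of measure $CL^{5/6}|Q|$. So $\mathcal A_0$ has measure at most $CL^{-1/12}|Q|$.

Every other tame orbit starting in $\mathcal A\cap\{I\in Q\}$ makes at least $cL^{1/12}/\log L$ visits to $\mathcal A$ which are more than $k_1+Dk$ passes apart. By \eqref{try} and the strong Markov property, all these attempts fail with probability at most $\exp(-L^{1/25})$. In the independent model we have thus proved
\begin{equation}\label{EV}
\mathbb EV(\eps,Q)\le CL^{-1/100}.
\end{equation}

\emph{Step 3: the true system.} In its first $3L$ passes, and as long as $|w|\ge L^{-3}$, an orbit can meet the support of $h_0$ only at steps in the set
\[
\mathcal N=\{n:\ |2\pi n/\lambda-ic_\eps|\le L^2\text{ for some }0\le i\le3L\}.
\]
The difference set $\mathcal N-\mathcal N$ has at most $CL^3$ elements. Call $(\eps,Q)$ \emph{good} if some $I\in Q$ satisfies $\|nI_1/\lambda\|>10\ell$ for all non-zero $n\in\mathcal N-\mathcal N$. For each $\eps$, the cubes that are not good have total volume at most $CL^3\ell$.

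At step $n$, the angle that appears in $g_j'$ is $\vp_1+2\pi nI_1/\lambda+\Ot(\eps^{1/2})$. Here $\vp_1$ is the initial angle and $I$ is any point of $Q$. For a good pair and a given initial point, different steps in $\mathcal N$ therefore use disjoint sets of coefficients, and these sets are fixed in advance. The orbit has the same law as in the independent model, up to pass $3L$ or the first pass with $|w|<L^{-3}$. So \eqref{EV} holds for the true system when $(\eps,Q)$ is good.

\emph{Step 4: all $\eps$ at once.} Consider the data with $|v|\le CL$ and $I\in2Q$ whose pass meets a given term of $g_j'$. They have measure at most $CL\ell|Q|$. By the invariance of $\mu$, changing one coefficient changes $V$ by at most $CL^2\ell$. By \eqref{mcd},
\begin{equation}\label{conc}
\operatorname{Prob}(V>\mathbb EV+1/L)\le2e^{-cL^6}.
\end{equation}

We claim that the pairs $(\eps,Q)$ can be divided into at most $e^{CL^4}$ classes, in each of which $V$ varies by at most $C/L$, for all values of the coefficients. To compare two pairs, we identify their initial data by rescaling $Q$ to the unit cube. Discard the orbits which, within $3L$ passes, have $|w|<2L^{-3}$ or come $L^{-3}$-close to the boundary of $\BB$. Their measure is at most $CL^{-2}|Q|$. For the others it suffices that the two orbits stay $L^{-4}$-close in $(v,s)$. Let $I_Q$ be the center of $Q$. There are two ranges of $\eps$.
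\begin{itemize}
\item If $\eps\ge e^{-L^2}$, the $3L$ passes take a time at most $CL^3$. By Gronwall's inequality it is enough to fix $(\eps,I_Q)$ with precision $e^{-L^4}$.
\item If $\eps<e^{-L^2}$, then \eqref{limit} holds with $I=I_Q$ and errors $O(\eps^{1/3})$. On $|v'|\ge L^{-3}$ this map has Lipschitz constant $CL^3$, so errors are amplified by at most $e^{CL\log L}$. The map depends only on $I_Q$ and on $c_\eps(I_Q,\omega)\in\tor^{d+2}$. It is enough to fix these with precision $e^{-L^2}$.
\end{itemize}
This proves the claim.

Choose one good pair in each class that contains any. By \eqref{EV}, \eqref{conc} and the Borel--Cantelli lemma, almost surely $V\le CL^{-1/100}$ for all large $L$ and all good pairs. Summing over the cubes proves the proposition.
\end{proof}

\paragraph{End of the proof of Theorem \ref{main}.} Take $f$ for which Propositions \ref{hit} and \ref{descent} hold. We enlarge $L_0$ to a large power of $2$ which depends only on $f$. Given $\delta$, choose finitely many targets of radius less than $\delta/6$ whose centers are $\delta/2$-dense in $J$.

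For small $\eps$ we define powers of two $L_1<\dots<L_n$, starting from the top. Let $L_n$ be the largest one not exceeding $\eps^{-\gamma_2}$. Let $L_{i-1}$ be the largest one with $L_{i-1}^{300}\le L_i$. We stop when $L_0\le L_1<L_0^{300}$. By \eqref{kstar} and the choice of $D$,
\[
k(L_{i+1})\le Dk(L_i),\qquad 2k_*\le Dk(L_n).
\]

Start from the set $\mathcal G_{k(L_1)}\cap\{I\in J_1\}$. By \eqref{low}, for large $\lambda$ it has measure at least $cL_1^{-1/200}$. Apply Proposition \ref{descent} with $L_1,\dots,L_n$ in turn, and then Proposition \ref{deep} for each target. The first $i$ stages take at most $3L_i$ passes, during which the action stays in $J_0$. Since $\mu$ is invariant, the initial points that fail at some stage have measure at most
\[
CL_1^{-1/100}+C\sum_{i<n}L_iL_{i+1}^{-1/100}+C_\delta L_n\eps^{\gamma_1/5}\le CL_1^{-1/100}+C_\delta\eps^{\gamma_1/10}.
\]
Only $C_\delta$ depends on $\delta$. If $L_0$ is large and $\eps<\eps_0(f,\delta)$, the remaining set $S$ satisfies
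\[
\mu(S)\ge cL_0^{-3/2}.
\]
This bound depends neither on $\eps$ nor on $\delta$.

After its first return, each orbit of $S$ enters all the balls $2\TT$, within a time $2\pi\eps^{-20}/\lambda+\Ot(1)\le\eps^{-20}$. Its action is therefore $\delta$-dense in $J$.

Finally, let the points of $S$ flow until their first return. This takes a time at least $\frac12\log(1/\eps)$, during which $|P|<C\eps$. The flux through $S$ is at least $c\eps$. The region swept thus has Lebesgue measure at least $c\,\eps\log(1/\eps)$, which is a fixed proportion of $\mathcal S_\eps$. These orbits have $xy\le A\eps/4$ near the saddle, so they also spend a time at least $c$ in $\{p^2+q^2<A\eps\}$. This gives the statement about that neighborhood, and Theorem \ref{main} is proved. \qed

\begin{thebibliography}{99}\small

\bibitem{A} V.~I. Arnold, Instability of dynamical systems with several degrees of freedom, \emph{Soviet Math. Dokl.} 5 (1964).

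\bibitem{BXY} A. Blumenthal, J. Xue and L.-S. Young, Lyapunov exponents for random perturbations of some area-preserving maps including the standard map, \emph{Ann. of Math.} 185 (2017).

\bibitem{CG} M.~J. Capi\'nski and M. Gidea, Arnold diffusion, quantitative estimates and stochastic behavior in the three-body problem, \emph{Comm. Pure Appl. Math.} 76 (2023); arXiv:1812.03665.

\bibitem{Chan} J. Chan, Method of variations of potential of quasi-periodic Schr\"odinger equations, \emph{Geom. Funct. Anal.} 17 (2008).

\bibitem{CL} Q. Chen and R. de la Llave, Analytic genericity of diffusing orbits in a priori unstable Hamiltonian systems, \emph{Nonlinearity} 35 (2022); arXiv:2103.03847.

\bibitem{CY} C.-Q. Cheng and J. Yan, Existence of diffusion orbits in a priori unstable Hamiltonian systems, \emph{J. Differential Geom.} 67 (2004).

\bibitem{Ch} B.~V. Chirikov, A universal instability of many-dimensional oscillator systems, \emph{Phys. Rep.} 52 (1979).

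\bibitem{Chu} V. Chulaevsky, Uniform Anderson localization, unimodal eigenstates and simple spectra in a class of ``haarsh'' deterministic potentials, \emph{J. Funct. Anal.} 267 (2014).

\bibitem{DH09} A. Delshams and G. Huguet, Geography of resonances and Arnold diffusion in a priori unstable Hamiltonian systems, \emph{Nonlinearity} 22 (2009).

\bibitem{DH11} A. Delshams and G. Huguet, A geometric mechanism of diffusion: rigorous verification in a priori unstable Hamiltonian systems, \emph{J. Differential Equations} 250 (2011).

\bibitem{DLS06} A. Delshams, R. de la Llave and T.~M. Seara, A geometric mechanism for diffusion in Hamiltonian systems overcoming the large gap problem, \emph{Mem. Amer. Math. Soc.} 179 (2006).

\bibitem{DLS08} A. Delshams, R. de la Llave and T.~M. Seara, Geometric properties of the scattering map of a normally hyperbolic invariant manifold, \emph{Adv. Math.} 217 (2008).

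\bibitem{FGKR} J. F\'ejoz, M. Guardia, V. Kaloshin and P. Rold\'an, Kirkwood gaps and diffusion along mean motion resonances in the restricted planar three-body problem, \emph{J. Eur. Math. Soc.} 18 (2016); arXiv:1109.2892.

\bibitem{Fe} N. Fenichel, Geometric singular perturbation theory for ordinary differential equations, \emph{J. Differential Equations} 31 (1979).

\bibitem{GL} A. Gaudilli\`ere and C. Landim, A Dirichlet principle for non reversible Markov chains and some recurrence theorems, \emph{Probab. Theory Related Fields} 158 (2014).

\bibitem{GLS} M. Gidea, R. de la Llave and T.~M. Seara, A general mechanism of diffusion in Hamiltonian systems: qualitative results, \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{G} A. Gorodetski, On stochastic sea of the standard map, \emph{Comm. Math. Phys.} 309 (2012).

\bibitem{HSY} B.~R. Hunt, T. Sauer and J.~A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992).

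\bibitem{Jo} C.~K.~R.~T. Jones, Geometric singular perturbation theory, in \emph{Dynamical Systems}, Lecture Notes in Math. 1609, Springer, 1995.

\bibitem{KZZ} V. Kaloshin, J. Zhang and K. Zhang, Normally hyperbolic invariant laminations and diffusive behaviour for the generalized Arnold example away from resonances, arXiv:1511.04835.

\bibitem{LMS} L. Lazzarini, J.-P. Marco and D. Sauzin, Measure and capacity of wandering domains in Gevrey near-integrable exact symplectic systems, \emph{Mem. Amer. Math. Soc.} 257 (2019).

\bibitem{McD} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge Univ. Press, 1989.

\bibitem{Mo} J. Moser, The analytic invariants of an area-preserving mapping near a hyperbolic fixed point, \emph{Comm. Pure Appl. Math.} 9 (1956).

\bibitem{P} J. Paradela, Non-local ergodic measures in symplectic dynamics, arXiv:2611.27429.

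\bibitem{PT} G.~N. Piftankin and D.~V. Treschev, Separatrix maps in Hamiltonian systems, \emph{Russian Math. Surveys} 62 (2007).

\bibitem{T04} D. Treschev, Evolution of slow variables in a priori unstable Hamiltonian systems, \emph{Nonlinearity} 17 (2004).

\bibitem{T12} D. Treschev, Arnold diffusion far from strong resonances in multidimensional a priori unstable Hamiltonian systems, \emph{Nonlinearity} 25 (2012).

\end{thebibliography}

\end{document}
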